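\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}

\begin{document}
\title[Sobolev growth for biharmonic and fractional NLS]{Small solutions of the cubic biharmonic Schr\"odinger equation on the two-torus can grow arbitrarily large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $\alpha>0$ consider the equation
\[
i\partial_tu=(-\Delta)^{\alpha/2}u\pm|u|^2u,\qquad x\in\T^2 .
\]
Colliander, Keel, Staffilani, Takaoka and Tao showed that for $\alpha=2$ a Sobolev norm of a solution can pass from an arbitrarily small to an arbitrarily large value. We prove this for the biharmonic equation $\alpha=4$, in $H^s$ for every $s>-2$ except $s=0$ and $s=2$, where conservation laws forbid it. The same phenomenon occurs for $\alpha=\frac12,3,6$ and for a residual set of $\alpha>0$. These results follow from an arithmetic criterion: a single non-degenerate resonant quartet of Gaussian integers that changes the lengths of the frequencies is enough.
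\end{abstract}
\maketitle

\section{Introduction}

Let $\T^2=(\R/2\pi\Z)^2$. For an \emph{order} $\alpha>0$ and a sign $\mu=\pm1$ we study
\begin{equation}\label{nls}
i\partial_tu=(-\Delta)^{\alpha/2}u+\mu|u|^2u,\qquad x\in\T^2 .
\end{equation}
This is the usual cubic Schr\"odinger equation for $\alpha=2$, the half-wave equation for $\alpha=1$, and the biharmonic equation for $\alpha=4$ (see \cite{KS}). The order $\alpha=\frac12$ is that of deep water waves and of the model in \cite{MMT}.

We call a pair $(\alpha,s)$ \emph{unstable} if, for both signs $\mu$ and all $\delta,K>0$, there are a time $T>0$ and a smooth solution of \eqref{nls} on $[0,T]\times\T^2$ such that $u(0)$ is a trigonometric polynomial and
\begin{equation}\label{growth}
\|u(0)\|_{H^s}<\delta,\qquad \|u(T)\|_{H^s}>K .
\end{equation}

Bourgain \cite{Bo} proposed the growth of Sobolev norms as a measure of the transfer of energy to high frequencies. Most of what is known concerns $\alpha=2$. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} proved that $(2,s)$ is unstable for $s>1$, and Guardia and Kaloshin \cite{GK} estimated the time needed. The construction was extended to $0<s<1$ in \cite{GHHMP}, to higher powers in \cite{GHP}, and to irrational tori in \cite{GiGu}. Chen \cite{Ch2} has recently constructed solutions whose $H^s$ norm tends to infinity; see also the announcement \cite{Note}. For $\alpha=1$ growth occurs already on the circle, through the Szeg\H{o} equation \cite{GeGr}, and unbounded orbits were found in \cite{Ch1}.

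The question has also been raised for other dispersion relations; see \cite{Ha} and the introduction of \cite{Ch1}. For \eqref{nls} with $\alpha\neq1,2$, the long-time results known to us are upper bounds. Wang \cite{Wa} bounded the high Sobolev norms polynomially in time when $\mu=1$ and $\alpha>1$. Bambusi and Sire \cite{BS} proved almost global existence of small solutions for almost every $\alpha>1$. We are not aware of any unstable pair with $s>\alpha/2$ and $\alpha\neq1,2$ in the literature.

\begin{prob}\label{prob:main}
Does the theorem of \cite{CKSTT} hold for the biharmonic equation? For which other orders does it hold?
\end{prob}

The difficulty is Diophantine. Identify $\Z^2$ with $\Z[i]$. A \emph{resonance} of order $\alpha$ is a quadruple $(p_1,p_2;q_1,q_2)$ of complex numbers with
\begin{equation}\label{res}
p_1+p_2=q_1+q_2,\qquad |p_1|^\alpha+|p_2|^\alpha=|q_1|^\alpha+|q_2|^\alpha .
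\end{equation}
As in the physics literature \cite{Ka}, we call it an \emph{angle resonance} if $\{|p_1|,|p_2|\}=\{|q_1|,|q_2|\}$, and a \emph{scale resonance} otherwise. The method of \cite{CKSTT} needs arbitrarily many generations of interlocking resonances. For $\alpha=2$ and given $p_1,p_2$, the possible $q_1$ form a circle, and the generations can be built because rational points are dense on it. For other orders the circle becomes a more complicated curve, in general a transcendental one. Scale resonances are then scarce, but they do occur. Two examples, of orders $4$ and $6$, are
\begin{align*}
(2+i,\ 4+2i;\ 4,\ 2+3i),&\qquad 5^2+20^2=16^2+13^2,\\
(2+2i,\ 7+2i;\ 2+5i,\ 7-i),&\qquad 8^3+53^3=29^3+50^3 .
\end{align*}

We show that one example is enough. A \emph{seed} of order $\alpha$ is a scale resonance of non-zero Gaussian integers such that
\begin{equation}\label{seed}
2|a|^\alpha\neq|b|^\alpha+|2a-b|^\alpha
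\end{equation}
whenever $a,b$ are entries in different positions. For $\alpha>1$, condition \eqref{seed} is automatic by Lemma \ref{lem:seed}. Put
\[
I_\alpha=(-\alpha/2,\infty)\setminus\{0,\alpha/2\}.
\]

\begin{thm}\label{thm:criterion}
If there is a seed of order $\alpha$, then $(\alpha,s)$ is unstable for every $s\in I_\alpha$.
\end{thm}

This answers the first question of Problem \ref{prob:main}.

\begin{thm}\label{thm:biharmonic}
Let $s>-2$, $s\neq0,2$, and let $\delta,K>0$. For either sign, the equation $i\partial_tu=\Delta^2u\pm|u|^2u$ on $\T^2$ has a global smooth solution satisfying \eqref{growth} for some $T>0$.
\end{thm}

For the second question we have a partial answer.

\begin{thm}\label{thm:orders}
The set of $\alpha>0$ such that $(\alpha,s)$ is unstable for every $s\in I_\alpha$ contains $\frac12,1,2,3,4,6$, and its complement in $(0,\infty)$ is of first category.
\end{thm}

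The same construction moves almost all of the kinetic energy.

\begin{cor}\label{cor:energy}
Suppose that there is a seed of order $\alpha$. Let $\sigma\geq0$, $0<\delta<1$ and $K>1$. Then there are $R,T>0$ and a smooth solution of \eqref{nls} on $[0,T]$ with $\|u(0)\|_{H^\sigma}<\delta$ such that, for $E=\sum_k|k|^\alpha|\hat u(0,k)|^2$,
\[
\sum_{|k|\leq R}|k|^\alpha|\hat u(0,k)|^2>(1-\delta)E,\qquad
\sum_{|k|\geq KR}|k|^\alpha|\hat u(T,k)|^2>(1-\delta)E .
\]
\end{cor}

From \cite{CKSTT} we take the scheme of generations, the approximation argument in $\ell^1$, and the theorem on their toy model, which is stated below as Proposition \ref{prop:toy}. Products of complex numbers also appear there, as a degenerate model of the frequency set. The new ingredient is an explicit rational family of frequency sets in which each scale resonance is a rotated and dilated copy of the seed. Angle resonances, which exist for every order, separate these copies. That the two kinds of resonance can form mixed clusters was observed for water waves by Kartashova \cite{Ka}.

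\section{Notation}

We write $\langle k\rangle=(1+|k|^2)^{1/2}$ and $\|u\|_{H^s}^2=\sum_k\langle k\rangle^{2s}|\hat u(k)|^2$. Put
\[
\Omega(k_1,k_2,k_3)=|k_1|^\alpha-|k_2|^\alpha+|k_3|^\alpha-|k_1-k_2+k_3|^\alpha .
\]
A triple $(k_1,k_2,k_3)$ is \emph{resonant} if $\Omega(k_1,k_2,k_3)=0$, and \emph{trivial} if $k_2\in\{k_1,k_3\}$. Trivial triples are resonant.

The \emph{pairs} of a resonance \eqref{res} are $\{p_1,p_2\}$ and $\{q_1,q_2\}$. A triple \emph{belongs} to the resonance if $\{k_1,k_3\}$ is one of the pairs and $k_2$ lies in the other. Given a seed, we put
\[
S=\{p_1,p_2,q_1,q_2\},\qquad P(s)=|p_1|^{2s}+|p_2|^{2s},\qquad Q(s)=|q_1|^{2s}+|q_2|^{2s}.
\]
Exchanging the two pairs of a seed gives a seed.

\section{Small resonances}

\begin{lem}\label{lem:seed}
Let $(p_1,p_2;q_1,q_2)$ be a scale resonance with non-zero entries.
\begin{enumerate}
\item No entry is the negative of another.
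\item $P(s)\neq Q(s)$ for all real $s\neq0,\alpha/2$.
\item If $\alpha>1$, then \eqref{seed} holds.
\item If \eqref{seed} holds, then the entries are distinct, and every non-trivial resonant triple of entries belongs to the resonance.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{res}, an equality $|p_j|=|q_{j'}|$ would give an angle resonance. So would $p_1+p_2=q_1+q_2=0$.

(2) Let $A=|p_1|^\alpha+|p_2|^\alpha$ and $r=2s/\alpha\neq0,1$. The function $x^r+(A-x)^r$ is strictly monotone on $(0,A/2]$. Evaluate it at the distinct points $\min_j|p_j|^\alpha$ and $\min_j|q_j|^\alpha$.

(3) Since $|\cdot|^\alpha$ is strictly convex, \eqref{seed} can fail only for $a=b$. We have seen that $p_j\neq q_{j'}$. If $p_1=p_2$ or $q_1=q_2$, then \eqref{res} and strict convexity make all four entries equal, which is impossible.

(4) Distinctness is clear. Let $D(a,b)=2|a|^\alpha-|b|^\alpha-|2a-b|^\alpha$. A non-trivial triple with a repeated entry is $(a,b,a)$, and $\Omega(a,b,a)=D(a,b)\neq0$. A triple of distinct entries which does not belong to the resonance is, up to reversal, $(a,a',b')$, where the pairs are $\{a,a'\}$ and $\{b,b'\}$. Here $a-a'+b'=2a-b$, and \eqref{res} gives $\Omega(a,a',b')=D(a,b)\neq0$.
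\end{proof}

\begin{lem}\label{lem:orders}
There are seeds of orders $\frac12,1,2,3,4,6$. The orders which admit a seed are dense in $(0,\infty)$.
\end{lem}

\begin{proof}
The following table lists scale resonances.
\[
\begin{array}{|c|l|l|}
\hline
\alpha&(p_1,p_2;q_1,q_2)&\text{second equation of \eqref{res}}\\
\hline
1/2&(-4,\ 49;\ 9,\ 36)&2+7=3+6\\
1&(15+20i,\ 15-20i;\ 16i,\ 30-16i)&25+25=16+34\\
2&(1+i,\ 2+2i;\ 1+2i,\ 2+i)&2+8=5+5\\
3&(5,\ -36+48i;\ -45,\ 14+48i)&5^3+60^3=45^3+50^3\\
4&(2+i,\ 4+2i;\ 4,\ 2+3i)&5^2+20^2=16^2+13^2\\
6&(2+2i,\ 7+2i;\ 2+5i,\ 7-i)&8^3+53^3=29^3+50^3\\
\hline
\end{array}
\]
The first is one of the collinear quartets of Dyachenko and Zakharov \cite{DZ}. Condition \eqref{seed} needs checking only in the first two rows. In the first row the twelve values of $|2a-b|$ are
\[
17,\ 18,\ 22,\ 23,\ 31,\ 44,\ 57,\ 62,\ 63,\ 76,\ 89,\ 102 .
\]
None is a square, whereas $|a|$ and $|b|$ are squares. In the second row no two entries are parallel, so $2|a|<|b|+|2a-b|$.

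For the density, define $y(\alpha)>0$ by
\[
1+y(\alpha)^2=\Bigl(\frac{1+3^\alpha}{2}\Bigr)^{2/\alpha}.
\]
The right side is the square of a power mean of $1$ and $3$. It is real analytic and strictly increasing on $(0,\infty)$, with values in $(3,9)$. Thus $(-1,3;1+iy,1-iy)$ is a scale resonance of order $\alpha$.

Each $|2a-b|^2$ is either constant in $\alpha$ or everywhere positive, so the twelve functions $D(a,b)$ are real analytic in $\alpha$. They are non-zero for $\alpha>1$, so their zeros are isolated. Finally, $y(\alpha)$ is rational for a dense set of $\alpha$. For each such $\alpha$ outside these zeros, clearing denominators gives a seed.
\end{proof}

\section{Proof of Theorem \ref{thm:criterion}}

\subsection{A parametric family of frequency sets}

Fix a seed and an integer $L\geq3$. We use complex parameters $z_m,w_m$, $1\leq m\leq L$, and refer to $m$ as a \emph{block}. We compute with rational functions of the $4L$ independent variables $z_m,w_m,\bar z_m,\bar w_m$, and write $|V|^2$ for $V\bar V$.

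Consider one block and omit its index. Its four \emph{mixed pairs} are
\[
\{p_1z,p_2w\},\quad\{p_2z,p_1w\},\quad\{q_1z,q_2w\},\quad\{q_2z,q_1w\}.
\]
To a mixed pair $\{a,b\}$ we attach the linear form $\ell=a+b$, the \emph{phase} $\theta=\ell/\bar\ell$, and the \emph{mirror pair} $\{\bar a\theta,\bar b\theta\}$. The mirror pair is the reflection of $\{a,b\}$ in the line $\R\ell$. Since $\bar a\theta+\bar b\theta=\ell$ and $|\theta|=1$, the two pairs form an angle resonance.

The four forms $\ell$ have the same non-zero sum of coefficients, and different coefficients of $z$. Hence no two of them are proportional, and none is proportional to $z$ or $w$. Put
\[
B_1=\{p_1z,p_2z,p_1w,p_2w\},\qquad B_2=\{q_1z,q_2z,q_1w,q_2w\}.
\]
Each of these sets is the union of two mixed pairs. Let $B_0$ and $B_3$ be the unions of the mirror pairs coming from $B_1$ and from $B_2$, respectively.

Write $B_e^{(m)}$ for these sets in block $m$, and define the product sets
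\[
\cY_m=B_3^{(1)}\cdots B_3^{(m-1)}B_0^{(m+1)}\cdots B_0^{(L)},\qquad
\Lambda_{3m-2+e}=\cY_mB_e^{(m)}\quad(0\leq e\leq3).
\]
The two descriptions of $\Lambda_{3m+1}$ agree. We obtain $J=3L+1$ \emph{generations} $\Lambda_1,\ldots,\Lambda_J$, whose union we denote by $\Lambda$. For $Y\in\cY_m$ we have the resonances
\begin{align*}
(Yp_1x,Yp_2x;\,Yq_1x,Yq_2x),&\qquad x\in\{z_m,w_m\},\\
(Ya,Yb;\,Y\bar a\theta,Y\bar b\theta),&\qquad \{a,b\}\text{ a mixed pair of block }m.
\end{align*}
We call them \emph{seed families} and \emph{mirror families}. The two pairs of a family lie in consecutive generations. For each $j<J$, the families joining $\Lambda_j$ and $\Lambda_{j+1}$ partition both of these sets.

Call the elements of $B_1\cup B_2$ \emph{active}. A \emph{word} over a set of blocks is a product of one element of $B_0\cup\dots\cup B_3$ from each of these blocks, with at most one active factor. The elements of $\Lambda$ and of $\cY_m$ are words. Unique factorization gives the following fact.
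\begin{enumerate}
\item[(W)] If two words over the same blocks have a constant ratio, then their factors coincide, except that the active factors may be $cx$ and $c'x$, with $c,c'\in S$ and the same variable $x$.
\end{enumerate}
In particular, the generations are disjoint and have $4^L$ elements each. By Lemma \ref{lem:seed}(1), the ratio of two words is never $-1$.

\subsection{There are no other resonances}

The torus $G=(S^1)^{2L}$ acts by rotating the parameters $z_m,w_m$ independently. The modulus of a word is $G$-invariant. So if a triple of words is resonant for all parameter values, then $|k_1-k_2+k_3|^2$ is $G$-invariant. This necessary condition is algebraic and does not involve $\alpha$. We now determine when it holds.

A \emph{term} is a function $cM\Theta$, where $c\in\C^*$, $\Theta$ is a product of distinct phases, and $M$ is a product of exactly one of $z_m,w_m,\bar z_m,\bar w_m$ from each block. Every element of $\Lambda$ is a term.

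\begin{lem}\label{lem:terms}
Let $v,v',v''$ be terms, let $V=v+v'+v''$, and suppose that $|V|^2$ is $G$-invariant. Let $\{a,b\}$ be a mixed pair of block $m$, with form $\ell$ and phase $\theta$.
\begin{enumerate}
\item If the three terms contain the same phases, then either all three are proportional or two of them have sum zero.
\item If $\theta$ occurs in $v''$ only, put $\rho=v/v'$. If $\theta$ occurs in $v$ and $v'$ only, put $\rho=\bar v/\bar v'$. In both cases $\rho=-1$ on the hyperplane $\ell=0$, and $\rho=c(z_m/w_m)^e$ for a constant $c$ and an integer $e$.
\item If $\theta$ occurs in none of the three terms and $v/v'$ is $a/b$ or $\bar a/\bar b$, then $v''=-v$ or $v''=-v'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Divide by the common phases. Distinct monomials $M$ transform by distinct characters of $G$. On a generic orbit we therefore have a trigonometric polynomial of constant modulus. Such a polynomial has at most one non-zero coefficient: otherwise its lexicographically first and last characters would contribute a non-constant character to the squared modulus. So at most one monomial survives in the sum, which proves the claim.

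(2) The function $V\bar V$ has no pole along $\ell=0$, since it would then have poles along the infinitely many rotated hyperplanes. A term $t$ not containing $\theta$ has neither a zero nor a pole along $\ell=0$, and the same holds for $\bar t$. If $t$ contains $\theta$, then $t$ has a simple zero there and $\bar t$ has a simple pole.

In the first case $\bar V$ has a pole, so $V$ vanishes on $\ell=0$, and hence so does $v+v'$. In the second case $V$ does not vanish on $\ell=0$. So $\bar V$ has no pole, and neither has $\bar v+\bar v'=\bar v'(\rho+1)$. In both cases $\rho=-1$ on $\ell=0$.

Now $\rho$ is a constant times a product of integer powers of the variables and of the forms $\ell',\bar\ell'$ attached to the other mixed pairs. Use $\ell=0$ to eliminate $w_m$. The factors which are forms in $z_m,w_m$ become non-zero multiples of $z_m$, and all other factors are unchanged. Since the result is constant, these other factors have exponent zero. They include every $\bar\ell'$, and the exponent of $\ell'$ is minus that of $\bar\ell'$. Only $z_m$ and $w_m$ remain, with opposite exponents.

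(3) The terms $v,v'$ contain the same phases and are not proportional. Suppose that $v''$ contains a different set of phases. Then (2), applied to another mixed pair, shows that $a/b$ or $\bar a/\bar b$ equals $-1$ on some hyperplane $\ell'=0$. This is false, because $\ell'$ divides neither $\ell$ nor $\bar\ell$. Now apply (1).
\end{proof}

\begin{lem}\label{lem:rigid}
Let $(k_1,k_2,k_3)\in\Lambda^3$ be a non-trivial triple such that $|k_1-k_2+k_3|^2$ is $G$-invariant. Then either its three entries lie in one seed family, or it belongs to a mirror family.
\end{lem}

\begin{proof}
Let $V$ be the sum of the terms $k_1,-k_2,k_3$. No two of them have sum zero, by non-triviality and (W). If they contain the same phases, then they are proportional by Lemma \ref{lem:terms}(1). Since $k_1\neq k_2$, (W) then places the three entries in one seed family.

Otherwise some phase $\theta$, attached to a mixed pair $\{a,b\}$ of a block $m$, occurs in exactly one or two of the terms. Name the terms $v,v',v''$ as in Lemma \ref{lem:terms}(2). There $e\neq0$, because $v+v'\neq0$.

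\emph{Case 1: $\theta$ occurs in $v''$ only.} We have $v/v'=c(z_m/w_m)^e$ with $e\neq0$. Hence the factors of $v$ and $v'$ in block $m$ are active and involve different variables. By (W), their remaining factors form the same word $Y\in\cY_m$. As $v+v'$ vanishes on $\ell=0$, we get
\[
\{v,v'\}=\{\gamma Ya,\gamma Yb\}
\]
for a constant $\gamma\neq0$. After exchanging $a$ and $b$ if necessary, $v''=\pm Y''\bar a\theta$, where $Y''$ is a word over the other blocks. Then
\[
V=\theta\,(\gamma Y\bar a+\gamma Y\bar b\pm Y''\bar a).
\]
Apply Lemma \ref{lem:terms}(3) to the bracket. Its last term cannot cancel $\gamma Y\bar b$, so $\pm Y''=-\gamma Y$. By (W), $Y''=Y$ and $\gamma=\pm1$. Only one of $k_1,-k_2,k_3$ is the negative of a word, so $\gamma=1$. Thus $\{k_1,k_3\}=\{Ya,Yb\}$ and $k_2=Y\bar a\theta$.

\emph{Case 2: $\theta$ occurs in $v$ and $v'$ only.} Since $e\neq0$, we may write $v=\pm Y\bar a\theta$ and $v'=\pm Y'\bar b\theta$, with words $Y,Y'$ over the other blocks. Both $\bar v/\bar v'$ and $a/b$ equal $-1$ on $\ell=0$. By (W), it follows that $Y=Y'$ and that the two signs agree. Both signs are therefore positive, and
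\[
\{k_1,k_3\}=\{Y\bar a\theta,Y\bar b\theta\},\qquad V=Ya+Yb-k_2 .
\]
Lemma \ref{lem:terms}(3) gives $k_2=Ya$ or $k_2=Yb$. So $k_2\in\Lambda$ has its active factor in block $m$, and $Y$ is proportional to an element of $\cY_m$. By (W), $Y\in\cY_m$. Again the triple belongs to a mirror family.
\end{proof}

\begin{prop}\label{prop:set}
There are $z_m,w_m\in\Q(i)$, with moduli between $1$ and $2$, at which the elements of $\Lambda$ take distinct non-zero values and every non-trivial resonant triple in $\Lambda^3$ belongs to a family.
\end{prop}

\begin{proof}
Let $\mathcal U\subset\C^{2L}$ be the open set where all moduli lie in $(1,2)$ and no form $\ell$ vanishes. The words are finite and non-zero on $\mathcal U$. A non-zero rational function of the parameters and their conjugates cannot vanish on an open subset of $\mathcal U$. Hence two distinct words agree only on a closed nowhere dense subset.

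Consider a non-trivial triple of words which belongs to no family. If its entries lie in one seed family, then $\Omega$ has no zero on $\mathcal U$, by homogeneity and Lemma \ref{lem:seed}(4). Otherwise, suppose that $\Omega=0$ on an open subset of $\mathcal U$. On that subset
\[
F=|k_1-k_2+k_3|^2=\bigl(|k_1|^\alpha-|k_2|^\alpha+|k_3|^\alpha\bigr)^{2/\alpha}
\]
depends only on the moduli of the parameters. The derivatives of $F$ along the rotations are rational functions which vanish there, so they vanish identically. Thus $F$ is $G$-invariant, contrary to Lemma \ref{lem:rigid}.

We therefore have to avoid only finitely many closed nowhere dense subsets of $\mathcal U$. This is possible because $\Q(i)^{2L}$ is dense in $\C^{2L}$.
\end{proof}

Fix such parameters and multiply all words by a common denominator $d$. From now on $\Lambda$ denotes the resulting subset of $\Z[i]\setminus\{0\}$. The moduli of the elements of $\Lambda_j$, with multiplicity, are
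\begin{equation}\label{moduli}
d\prod_{m=1}^L|c_mx_m|,\qquad x_m\in\{z_m,w_m\},\qquad
c_m\in\begin{cases}\{q_1,q_2\},&m\leq j/3,\\ \{p_1,p_2\},&m>j/3.\end{cases}
\end{equation}
Consequently the sums $W_j(s)=\sum_{k\in\Lambda_j}|k|^{2s}$ satisfy
\begin{equation}\label{ratio}
\frac{W_{J-2}(s)}{W_3(s)}=\Bigl(\frac{Q(s)}{P(s)}\Bigr)^{L-2}.
\end{equation}

\subsection{From frequency sets to solutions}

The toy model of \cite{CKSTT} is the system
\begin{equation}\label{toy}
-i\beta_j'=-|\beta_j|^2\beta_j+2\bar\beta_j(\beta_{j-1}^2+\beta_{j+1}^2),\qquad 1\leq j\leq J,
\end{equation}
with $\beta_0=\beta_{J+1}=0$. We use the following theorem without proof.

\begin{prop}[{\cite[Proposition 2.2]{CKSTT}}]\label{prop:toy}
For $J\geq10$ and every small $\epsilon>0$, there are a solution of \eqref{toy} and a time $T_0>0$ such that
\begin{align*}
|\beta_3(0)|&\geq1-\epsilon,& |\beta_j(0)|&\leq\epsilon\quad(j\neq3),\\
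|\beta_{J-2}(T_0)|&\geq1-\epsilon,& |\beta_j(T_0)|&\leq\epsilon\quad(j\neq J-2).
\end{align*}
\end{prop}

The system \eqref{toy} conserves $\sum_j|\beta_j|^2$ and is invariant under $\beta(\tau)\mapsto\lambda\beta(\lambda^2\tau)$. So for any $\eta>0$ we may choose a solution and a time $T_0$ with
\begin{equation}\label{conc}
\sum_j|\beta_j|^2=1,\qquad|\beta_3(0)|^2>1-\eta,\qquad|\beta_{J-2}(T_0)|^2>1-\eta .
\end{equation}

Let $\Phi(\tau,k_1,k_2,k_3)$ be continuous in $\tau$, with $|\Phi|\leq1$. In $\ell^1(\Z^2)$, whose norm we write as $\|\cdot\|$, consider
\begin{equation}\label{ode}
ia'=\mu\,\cN_\Phi(\tau,a),\qquad
\cN_\Phi(\tau,a)_k=\sum_{k_1-k_2+k_3=k}\Phi(\tau,k_1,k_2,k_3)\,a_{k_1}\bar a_{k_2}a_{k_3}.
\end{equation}
On the ball of radius $r$ the map $\cN_\Phi(\tau,\cdot)$ has Lipschitz constant $3r^2$. So solutions exist and are unique as long as they stay bounded. For $\sigma\geq0$ we also have
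\[
\|\langle k\rangle^\sigma\cN_\Phi(\tau,a)\|\leq3^{\sigma+1}\|a\|^2\,\|\langle k\rangle^\sigma a\|.
\]
Hence rapid decay in $k$ persists throughout the time of existence.

\begin{lem}\label{lem:stab}
Let $b$ solve \eqref{ode} on $[0,T_0]$, and let $\Phi_n$ be multipliers of the same kind such that
\[
e_n=\sup_{0\leq\tau\leq T_0}\Bigl\|\int_0^\tau(\cN_{\Phi_n}-\cN_\Phi)(t,b(t))\,dt\Bigr\|\longrightarrow0 .
\]
Then for large $n$ the solution $a^{(n)}$ with multiplier $\Phi_n$ and datum $b(0)$ exists on $[0,T_0]$, and $a^{(n)}\to b$ in $\ell^1$ uniformly on this interval.
\end{lem}

\begin{proof}
Put $r=1+\max\|b\|$ and $f=\|a^{(n)}-b\|$. As long as $f\leq1$ we have $f(\tau)\leq e_n+3r^2\int_0^\tau f$, and so $f\leq e_n\exp(3r^2T_0)$ by Gronwall's inequality. For large $n$ this bound is less than $1$, so it holds on all of $[0,T_0]$.
\end{proof}

\begin{prop}\label{prop:transfer}
Let $\beta$ solve \eqref{toy} and satisfy \eqref{conc}. Let $\varepsilon_n>0$ satisfy $n^\alpha/\varepsilon_n^2\to\infty$, and put $T_n=T_0/\varepsilon_n^2$. For large $n$, equation \eqref{nls} has a smooth solution $u_n$ on $[0,T_n]$ such that $\hat u_n(0)$ is supported in $n\Lambda$ and, for $k\in\Lambda_j$,
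\[
|\hat u_n(0,nk)|=\varepsilon_n|\beta_j(0)|,\qquad
|\hat u_n(T_n,nk)|=\varepsilon_n\bigl(|\beta_j(T_0)|+o(1)\bigr).
\]
\end{prop}

\begin{proof}
Let $\Phi$ be the indicator function of the resonant triples. Suppose that $b$ is supported in $\Lambda$ and equals $g_j$ on $\Lambda_j$, and put $g_0=g_{J+1}=0$. By Proposition \ref{prop:set}, $\cN_\Phi(b)$ is supported in $\Lambda$, and on $\Lambda_j$ it equals
\[
2\Bigl(\sum_k|b_k|^2\Bigr)g_j-|g_j|^2g_j+2\bar g_j(g_{j-1}^2+g_{j+1}^2).
\]
The first two summands come from the trivial triples. The last comes from the families through the given point, each of which contributes two triples. So we obtain a solution $b$ of \eqref{ode} by taking
\[
g_j=e^{2i\cdot4^L\tau}\beta_j\quad\text{if }\mu=-1,\qquad
g_j=e^{-2i\cdot4^L\tau}\bar\beta_j\quad\text{if }\mu=1 .
\]

Next, the function
\[
u_n(t,x)=\varepsilon_n\sum_ka_k(\varepsilon_n^2t)\,e^{i(nk\cdot x-n^\alpha|k|^\alpha t)}
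\]
solves \eqref{nls} exactly when $a$ solves \eqref{ode} with the multiplier $\Phi_n=e^{-i\lambda_n\tau\Omega}$, where $\lambda_n=n^\alpha/\varepsilon_n^2$. The integrand in Lemma \ref{lem:stab} is a sum over the finitely many non-resonant triples in $\Lambda^3$. One integration by parts gives $e_n=O(\lambda_n^{-1})$, so the lemma applies. The solution is smooth because $b(0)$ has finite support.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $s\in I_\alpha$. By Lemma \ref{lem:seed}(2) we may order the pairs of the seed so that $Q(s)>P(s)$. Write $W_j=W_j(s)$. By \eqref{ratio}, we can choose $L$ with $W_{J-2}/W_3>8K^2/\delta^2$. Then choose $\eta\leq\frac12$ with $\eta\max_jW_j\leq W_3$, and $\beta$ as in \eqref{conc}.

Put $\varepsilon_n=cn^{-s}$, where $c^2=\delta^2/(4W_3)$. Since $\alpha+2s>0$, Proposition \ref{prop:transfer} applies. For $k\in\Lambda$ we have $k\neq0$, so $n^{-2s}\langle nk\rangle^{2s}\to|k|^{2s}$. Therefore
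\[
\lim_{n\to\infty}\|u_n(0)\|_{H^s}^2=c^2\sum_jW_j|\beta_j(0)|^2\leq2c^2W_3<\delta^2,
\]
whereas
\[
\liminf_{n\to\infty}\|u_n(T_n)\|_{H^s}^2\geq\tfrac12c^2W_{J-2}>K^2 .
\]
Any large $n$ gives \eqref{growth}.
\end{proof}

\section{Proof of Theorem \ref{thm:biharmonic} and Theorem \ref{thm:orders}}

\begin{proof}[Proof of Theorem \ref{thm:biharmonic}]
By Lemma \ref{lem:orders} and Theorem \ref{thm:criterion}, only global existence remains to be shown. Smooth solutions conserve $\|u\|_{L^2}$ and $\frac12\|\Delta u\|_{L^2}^2+\frac\mu4\|u\|_{L^4}^4$. The Gagliardo--Nirenberg inequality
\[
\|u\|_{L^4}^4\leq C\|u\|_{H^2}\|u\|_{L^2}^3
\]
then bounds $\|u(t)\|_{H^2}$ in terms of $\|u(0)\|_{H^2}$, for either sign. This bounds the $\ell^1$ norm of $\hat u(t)$, so the solution is global and smooth.
\end{proof}

The same conservation laws show that $s=0$ and $s=2$ have to be excluded.

\begin{proof}[Proof of Theorem \ref{thm:orders}]
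The six explicit orders are covered by Lemma \ref{lem:orders} and Theorem \ref{thm:criterion}.

For an integer $\nu\geq1$, let $O_\nu\subset(0,\infty)\times\R$ be the set of pairs $(\alpha,s)$ which satisfy the definition of instability for $\delta=1/\nu$ and $K=\nu$. We claim that $O_\nu$ is open. Keep the datum and the time $T$ fixed. The first inequality in \eqref{growth} is an open condition on $s$. The second already holds for a finite partial sum of the Fourier series. The coefficients of $u(T)$ depend continuously on $\alpha$, by Lemma \ref{lem:stab} with $\Phi=e^{-i\tau\Omega}$: along a convergent sequence of orders, $e_n\to0$ by dominated convergence. This proves the claim.

For a compact interval $I$ with rational endpoints, the sets
\[
V_I=\{\alpha:\ I\subset I_\alpha\},\qquad U_{I,\nu}=\{\alpha:\ \{\alpha\}\times I\subset O_\nu\}
\]
are open. By Theorem \ref{thm:criterion}, $U_{I,\nu}$ contains every order in $V_I$ which admits a seed. By Lemma \ref{lem:orders}, $V_I\setminus U_{I,\nu}$ is therefore nowhere dense. If $\alpha$ lies in none of these countably many sets, then $(\alpha,s)\in O_\nu$ for every $s\in I_\alpha$ and every $\nu$.
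\end{proof}

\section{Proof of Corollary \ref{cor:energy}}

Let $A=P(\alpha/2)=Q(\alpha/2)$. The function $x\log x+(A-x)\log(A-x)$ is strictly monotone on $(0,A/2]$. We may therefore order the pairs of the seed so that
\[
\kappa=\frac1A\sum_{j=1}^2\bigl(|q_j|^\alpha\log|q_j|-|p_j|^\alpha\log|p_j|\bigr)>0 .
\]

By \eqref{moduli}, $W=W_j(\alpha/2)$ does not depend on $j$. Give $k\in\Lambda_j$ the probability $|k|^\alpha/W$. Then $\log(|k|/d)$ is a sum of $L$ independent variables, each bounded in terms of the seed alone, so its variance is $O(L)$. Its mean on $\Lambda_{J-2}$ exceeds its mean on $\Lambda_3$ by $(L-2)\kappa$. For large $L$, Chebyshev's inequality thus gives a number $R_0$ such that $|k|\leq R_0$ on $\Lambda_3$ and $|k|\geq KR_0$ on $\Lambda_{J-2}$, each with probability at least $1-\delta/2$.

Apply Proposition \ref{prop:transfer} with $\eta=\delta/2$ and $\varepsilon_n=n^{-\sigma-1}$, and put $R=nR_0$. Then $\|u_n(0)\|_{H^\sigma}\to0$ and $E=\varepsilon_n^2n^\alpha W$. Both sums in the corollary are at least $\bigl((1-\delta/2)^2+o(1)\bigr)E$, which exceeds $(1-\delta)E$ for large $n$. \qed

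\section{Further remarks and open problems}

For $-\alpha/2<s<0$, the times $T_n$ in the proof of Theorem \ref{thm:criterion} tend to zero. In this range the theorem therefore gives norm inflation at the origin. All our instability statements pass to $\T^d$, $d\geq3$, by taking solutions which depend on two variables only.

The criterion is close to the limit of what quartic resonances can do. If $\Z[i]$ contains no scale resonance of order $\alpha$, then the resonant system conserves the mass on every circle $|k|=\text{const}$, and hence every Sobolev norm. For $\alpha=2m$, a scale resonance gives a non-trivial solution of $a^m+b^m=c^m+d^m$ in non-negative integers. No such solution is known for $m\geq5$.

\begin{prob}
Are there seeds of orders $\frac32$, $5$ or $8$? Is $(\alpha,s)$ unstable for every $\alpha>0$ and every $s>\alpha/2$?
\end{prob}

Our initial data depend on $K$, so we do not obtain an unbounded orbit. In view of \cite{Ch1,Ch2}, the next question is the following.

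\begin{prob}
Does the cubic biharmonic equation on $\T^2$ have a solution which is unbounded in $H^s$ for some $s>2$?
\end{prob}

\begin{thebibliography}{99}

\bibitem{BS} D. Bambusi and Y. Sire, \emph{Almost global existence for a fractional Schr\"odinger equation on spheres and tori}, arXiv:1301.2062.

\bibitem{Bo} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume (2000), Part I, 32--56.

\bibitem{Ch1} X. Chen, \emph{Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930.

\bibitem{Ch2} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. \textbf{181} (2010), 39--113. Numbering as in arXiv:0808.1742.

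\bibitem{DZ} A. I. Dyachenko and V. E. Zakharov, \emph{Is free-surface hydrodynamics an integrable system?}, Phys. Lett. A \textbf{190} (1994), 144--148.

\bibitem{GeGr} P. G\'erard and S. Grellier, \emph{Effective integrable dynamics for a certain nonlinear wave equation}, Anal. PDE \textbf{5} (2012), 1139--1155.

\bibitem{GiGu} F. Giuliani and M. Guardia, \emph{Sobolev norms explosion for the cubic NLS on irrational tori}, arXiv:2110.15845.

\bibitem{GHHMP} M. Guardia, Z. Hani, E. Haus, A. Maspero and M. Procesi, \emph{Strong nonlinear instability and growth of Sobolev norms near quasiperiodic finite gap tori for the 2D cubic NLS equation}, J. Eur. Math. Soc. \textbf{25} (2023), 1497--1551.

\bibitem{GHP} M. Guardia, E. Haus and M. Procesi, \emph{Growth of Sobolev norms for the analytic NLS on $\T^2$}, Adv. Math. \textbf{301} (2016), 615--692.

\bibitem{GK} M. Guardia and V. Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. \textbf{17} (2015), 71--149.

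\bibitem{Ha} Z. Hani, \emph{Out-of-equilibrium dynamics and statistics of dispersive PDE}, Journ\'ees \'Equations aux d\'eriv\'ees partielles (2016), Expos\'e V.

\bibitem{KS} V. I. Karpman and A. G. Shagalov, \emph{Stability of solitons described by nonlinear Schr\"odinger-type equations with higher-order dispersion}, Physica D \textbf{144} (2000), 194--210.

\bibitem{Ka} E. Kartashova, \emph{Exact and quasi-resonances in discrete water-wave turbulence}, arXiv:math-ph/0701077.

\bibitem{MMT} A. J. Majda, D. W. McLaughlin and E. G. Tabak, \emph{A one-dimensional model for dispersive wave turbulence}, J. Nonlinear Sci. \textbf{7} (1997), 9--44.

\bibitem{Wa} J. Wang, \emph{Polynomial growth of Sobolev norms of solutions of the fractional NLS equation on $\T^d$}, arXiv:2603.24906.

\bibitem{Note} \emph{A note on the sharp growth of Sobolev norms for the defocusing cubic NLS on the square torus}, arXiv:2612.24938.

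\end{thebibliography}
\end{document}
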